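\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{\LARGE Nonexistence of bilipschitz embeddings of the
five-dimensional Heisenberg group into complex uniformly convex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Neither the Laakso space nor the Heisenberg group admits a bilipschitz
embedding into a Banach space with the Radon-Nikod\'ym property. The
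Laakso space embeds into $L_1$, whereas the Heisenberg group, by a
theorem of Cheeger and Kleiner, does not. We find one geometric
obstruction behind both theorems on the Heisenberg group in dimension
five: a complex Banach space containing this group has a bounded convex
subset all of whose slices contain discs of a fixed radius. In
particular, the group embeds into no complex uniformly convex space. If
the modulus of complex convexity has power type, the distortion of the
discrete ball of radius $n$ grows at least like a power of $\log n$.
Consequently, the discrete group is a test space for finite cotype among
Banach lattices and unitary ideals. The obstruction also applies to a
two-dimensional Laakso space. In contrast, the Heisenberg group does
embed into a space with the analytic Radon-Nikod\'ym property.
\end{abstract}

{\small\noindent{\bf Keywords.} complex uniform convexity, doubling
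metric space, Heisenberg group, Laakso space, Radon-Nikod\'ym
property}\medskip

{\small\noindent{\bf 2020 Mathematics Subject Classification.} Primary:
46B85; Secondary: 30L05, 46B20, 46B22, 46B42.}

\section{Introduction}

Bilipschitz embeddability of a few concrete metric spaces detects
convexity properties of Banach spaces. Diamond graphs and Laakso graphs
each characterize superreflexivity \cite{JS09}, although neither family
embeds uniformly into the other, as Ostrovska and Ostrovskii showed
\cite{OO17}. Their infinite versions embed into no space with the
Radon-Nikod\'ym property (RNP) \cite{CK09,Ost11}, but they do embed into
$L_1$ \cite{GNRS04}. Heisenberg groups, which are doubling like the
Laakso space, embed neither into spaces with the RNP nor into $L_1$.
Since $L_1$ fails the RNP, one is led to ask which property of its
geometry keeps the Heisenberg group out, and which other spaces share
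that property. Our purpose is to show that, in dimensions five and
higher, complex convexity is such a property.

\begin{definition}\label{D:Heis}
The {\it five-dimensional Heisenberg group} $\HH$ is $\CC^2\times\RR$
with the product
\[
(z,t)(z',t')=\bigl(z+z',\ t+t'+2\operatorname{Im}(z_1\overline{z_1'}+z_2\overline{z_2'})\bigr).
\]
It carries the left-invariant metric $d(p,q)=|p^{-1}q|$, where
$|(z,t)|=(|z|^4+t^2)^{1/4}$. The automorphism $\delta_r(z,t)=(rz,r^2t)$
multiplies distances by $r$ and multiplies Lebesgue measure, which is
bi-invariant, by $r^6$. The {\it discrete Heisenberg group} is
$\HH_\ZZ=(\ZZ+i\ZZ)^2\times\ZZ$. On it, $d$ is equivalent to any word
metric. We write $B_n=\{p\in\HH_\ZZ:|p|\le n\}$.
\end{definition}

A map $f$ from a metric space to a Banach space is a {\it
$D$-bilipschitz embedding} if, after multiplication by a positive number,
it satisfies $d(p,q)/D\le\|f(p)-f(q)\|\le d(p,q)$ for all $p,q$.

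The known nonembeddability theorems for Heisenberg groups come from two
sources. The first is differentiation. It excludes targets with the RNP
\cite{CK06,LN06} and has sharp quantitative counterparts for uniformly
convex targets \cite{ANT13,LN14}. The second is the representation of
$L_1$ metrics by cuts. Cheeger and Kleiner \cite{CK10} combined it with
the theory of sets of finite perimeter to exclude $L_1$. Cheeger, Kleiner
and Naor \cite{CKN11} bounded the distortion from below by a power of
$\log n$, and Naor and Young \cite{NY18,NY22} found the exact powers. The
qualitative theorem was extended to all nonabelian Carnot groups in
\cite{EGLNN}. Cuts are not available in a general Banach space, and we
work instead with the following classical notion.

\begin{definition}\label{D:PL}
For a nonzero complex Banach space $X$, let
\[
H_X(\varepsilon)=\inf\left\{\frac1{2\pi}\int_0^{2\pi}\|x+e^{i\theta}y\|\,d\theta-1:\ \|x\|=1,\ \|y\|=\varepsilon\right\}.
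\]
The space $X$ is {\it complex uniformly convex} (or {\it uniformly
PL-convex}) if $H_X(\varepsilon)>0$ for all $\varepsilon>0$. Its modulus
has {\it power type} $q$ if $H_X(\varepsilon)\ge c\varepsilon^q$ for some
$c>0$ and all $\varepsilon\in(0,1]$.
\end{definition}

The notion goes back to Globevnik \cite{Glo75}. This form of it is due to
Davis, Garling and Tomczak-Jaegermann \cite{DGT84}, and the two forms are
equivalent \cite{Dil86}. The mean of $\|x+se^{i\theta}y\|-\|x\|$ is a
nonnegative convex function of $s$ which vanishes at $0$. Hence $H_X$ is
nondecreasing, and by homogeneity
\begin{equation}\label{E:PL}
\frac1{2\pi}\int_0^{2\pi}\|x+e^{i\theta}y\|\,d\theta\ge\|x\|+H_X(\varepsilon)
\qquad\text{if }\|x\|\le1,\ \|y\|\ge\varepsilon.
\end{equation}
Clearly $H_X(\varepsilon)\le\varepsilon$. Up to renorming, the complex
uniformly convex spaces include all superreflexive spaces, $L_1$, all
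Banach lattices and unitary ideals of finite cotype, and all preduals of
von Neumann algebras. The class is also stable under the passage from $X$
to $L_1(X)$; see Section \ref{S:Conseq}. To cover the RNP as well, we
introduce a nonuniform version.

\begin{definition}\label{D:Dent}
(i) A {\it slice} of a nonempty bounded set $K\subset X$ is a set
\[
\{x\in K:\re x^*(x)>\sup\nolimits_K\re x^*-\alpha\},
\]
where $\|x^*\|=1$ and $\alpha>0$. A {\it disc of radius} $\varepsilon$ is
a set $\{x+\zeta y:\zeta\in\CC,\ |\zeta|\le1\}$ with $\|y\|=\varepsilon$.

(ii) A complex Banach space $X$ is {\it disc dentable} if, for every
$\varepsilon>0$, every nonempty bounded convex subset of $X$ has a slice
containing no disc of radius $\varepsilon$.
\end{definition}

\begin{remark}\label{R:Dent}
A space with the RNP is disc dentable, because its bounded sets have
slices of arbitrarily small diameter \cite[Chapter 5]{BL00}. A complex
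uniformly convex space is disc dentable too. Indeed, suppose that
$\sup_K\|x\|=1$, and take a functional norming a point of $K$ of norm
close to $1$. A thin slice defined by it consists of vectors of norm
greater than $1-H_X(\varepsilon)$. By \eqref{E:PL}, this slice contains
no disc of radius $\varepsilon$.
\end{remark}

Our main result consists of the next theorem and its quantitative
counterpart.

\begin{theorem}\label{T:Main}
Let $X$ be a disc dentable Banach space and let $F:\HH\to X$ be
Lipschitz. Then
\[
\lim_{r\downarrow0}\frac{\|F(p\,(0,r^2))-F(p)\|}{r}=0
\qquad\text{for almost every }p\in\HH.
\]
In particular, $\HH$ admits no bilipschitz embedding into $X$.
\end{theorem}

\begin{theorem}\label{T:Quant}
There is an absolute constant $a>0$ with the following property. If
$n,D\ge2$ and $B_n$ admits a $D$-bilipschitz embedding into a complex
Banach space $X$, then
\[
H_X(D^{-a})\le a(\log n)^{-1/4}.
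\]
Hence $\HH_\ZZ$ admits no bilipschitz embedding into a complex uniformly
convex space. If the modulus of $X$ has power type $q$, then
$D\ge c_X(\log n)^{1/(4aq)}$, where $c_X>0$ does not depend on $n$.
\end{theorem}

Real spaces are handled by complexification. The nonembeddability
statements pass to Heisenberg groups of higher dimension, since these
contain $\HH$.

The proof perturbs a probability density by the real part of an analytic
function. This device is familiar from Riesz product proofs of Paley's
inequality and from Pisier's observation that $L_1/H_1$ has no equivalent
complex uniformly convex norm (see \cite{DGT84}). We apply it to averages
of a derivative of $F$, using solutions of tangential Cauchy-Riemann
equations as the analytic functions. The iteration over scales in
Theorem \ref{T:Quant} is in the spirit of the self-improvement argument
of \cite{JS09}.

Our terminology follows \cite{Ost13} for metric embeddings and
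\cite{LT79} for Banach lattices.

\section{Proof of the main result}

We may assume that $F:\HH\to X$ is $1$-Lipschitz. Function spaces are
complex, $\Sch$ is the Schwartz space, and $C$ denotes absolute constants
whose value may change. The vector fields
\[
X_j=\partial_{x_j}+2y_j\partial_t,\qquad
Y_j=\partial_{y_j}-2x_j\partial_t\qquad(z_j=x_j+iy_j,\ j=1,2)
\]
are left-invariant, and $[X_j,Y_j]=-4\partial_t$. A {\it horizontal
field} is a complex linear combination $Z$ of them, and $\overline Z$ is
the combination with the conjugate coefficients. Let $|Z|$ be the sum of
the moduli of the four coefficients.

Although $F$ may be nowhere differentiable, averages of its derivatives
make sense. Put
\[
I_Z\eta=-\int_\HH F(q)\,Z\eta(q)\,dq,\qquad\eta\in\Sch(\HH).
\]
Each of the four basic fields generates right translation by a subgroup
$\{(su,0):s\in\RR\}$ with $|u|=1$. For such a field,
\[
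I_Z\eta=\lim_{s\to0}\int_\HH\frac{F(q\,(su,0))-F(q)}{s}\,\eta(q)\,dq .
\]
Therefore, for every horizontal $Z$, the map $I_Z$ extends to an operator
$L_1(\HH)\to X$ of norm at most $|Z|$.

For $p\in\HH$ and $r>0$, let
$\eta_{p,r}(q)=r^{-6}\eta(\delta_{1/r}(p^{-1}q))$. This operation
preserves integrals and $L_1$ norms, and for $\eta\in\Sch(\HH)$ we have
\begin{equation}\label{E:Scale}
I_Z\eta_{p,r}=-\int_\HH\frac{F(p\,\delta_rq)}{r}\,Z\eta(q)\,dq .
\end{equation}

The first lemma explains where discs come from.

\begin{lemma}\label{L:Disc}
Let $Z\ne0$ be a horizontal field and let $\varphi\in\Sch(\HH)$ satisfy
$\overline Z\varphi=0$. Then $\int\varphi=0$ and
$I_Z\overline\varphi_{p,r}=0$ for all $p,r$. If $w\ge|\varphi|$ is a
probability density and $|\zeta|\le1$, then $w+\re(\zeta\varphi)$ is a
probability density, and
\begin{equation}\label{E:Disc}
I_Z\bigl(w+\re(\zeta\varphi)\bigr)_{p,r}=I_Zw_{p,r}+\frac\zeta2\,I_Z\varphi_{p,r}.
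\end{equation}
\end{lemma}

\begin{proof}
Choose a complex linear combination $\ell$ of $x_1,y_1,x_2,y_2$ with
$\overline Z\ell=1$. Then $\varphi=\overline Z(\ell\varphi)$ has integral
zero. Since $Z\overline\varphi=0$, formula \eqref{E:Scale} gives
$I_Z\overline\varphi_{p,r}=0$. The rest follows from
$2\re(\zeta\varphi)=\zeta\varphi+\overline\zeta\,\overline\varphi$.
\end{proof}

The next lemma is the main step. It recovers the increments of $F$ along
the center of $\HH$ from the radii of such discs.

\begin{lemma}\label{L:Span}
There are a compact metric space $\Omega$ with a probability measure
$d\omega$ and a continuous family of horizontal fields $Z_\omega$,
$0<|Z_\omega|\le1$, with the following property. For each $R\ge2$ there
is a continuous map $\omega\mapsto\varphi^\omega\in\Sch(\HH)$,
independent of $X$ and $F$, such that:
\begin{itemize}
\item[{\rm(a)}] $\overline{Z_\omega}\,\varphi^\omega=0$;
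\item[{\rm(b)}] each Schwartz seminorm of $\varphi^\omega$ is at most
$R^k$, where $k$ depends only on the seminorm;
\item[{\rm(c)}] for all $p\in\HH$ and $r>0$,
\[
\left\|\frac{F(p\,(0,r^2))-F(p)}r-\int_\Omega I_{Z_\omega}\varphi^\omega_{p,r}\,d\omega\right\|\le\frac CR .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Call a family of Schwartz functions depending on $R$ {\it moderate} if it
obeys bounds as in (b), uniformly in any further parameters. Let
$\mathcal M$ be the space of moderate families of the form
\[
\psi(z,t)=\int\widehat\psi(z,\lambda)e^{i\lambda t}\,d\lambda,
\qquad\widehat\psi(z,\lambda)=0\ \text{ for }\lambda\notin[R^{-3},R^3].
\]
It is stable under horizontal fields and under $\partial_t^{-1}$, which
divides $\widehat\psi$ by $i\lambda$.\medskip

{\it Step 1. A smooth substitute for the increment.} Fix a probability
density $\rho\in\Sch(\CC^2)$. Fix a real $\chi\in\Sch(\RR)$ such that
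$\int\chi(t)e^{-i\lambda t}dt$ equals $1$ for $|\lambda|\le\frac12$ and
$0$ for $|\lambda|\ge1$. Put
\[
h(t)=R^2\chi(R^2t)-R^{-2}\chi(R^{-2}t),\qquad
\kappa(z,t)=R^4\rho(Rz)\bigl(h(t-1)-h(t)\bigr).
\]
The Fourier transform of $h$ is supported in
$\frac12R^{-2}\le|\lambda|\le R^2$. As $\kappa$ is real, it is the sum of
an element of $\mathcal M$ and its conjugate.

Let $f:\HH\to X$ be $1$-Lipschitz. Then
\[
\|f(z,t)-f(z,t')\|\le|t-t'|^{1/2},\qquad\|f(z,t)-f(0,t)\|\le|z|.
\]
Hence the first term of $h$ contributes $f(0,1)-f(0,0)$ to
$\int f\kappa$, up to an error $C/R$. The second term gives rise to the
kernel $k(t)=R^{-2}\bigl(\chi(R^{-2}(t-1))-\chi(R^{-2}t)\bigr)$. It
satisfies $\int k=0$ and, by the mean value theorem,
$\int|t|^{1/2}|k(t)|\,dt\le C/R$. Thus
\begin{equation}\label{E:Kappa}
\left\|f(0,1)-f(0,0)-\int_\HH f\kappa\right\|\le\frac CR .
\end{equation}
Apply this to $f(q)=F(p\,\delta_rq)/r$ and recall \eqref{E:Scale}. We see
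that it suffices to write
$-\kappa=\int_\Omega Z_\omega\varphi^\omega\,d\omega$ with (a) and
(b).\medskip

{\it Step 2. An identity on $\CC^2$.} Let $S^3$ be the unit sphere of
$\CC^2$, with its invariant probability measure $du$. For $u\in S^3$,
consider the operators on $\Sch(\CC^2)$ given by
\[
a_u^*=\frac1{\sqrt2}\sum_{j=1}^2u_j(\partial_{z_j}-\overline z_j),\qquad
a_u=-\frac1{\sqrt2}\sum_{j=1}^2\overline u_j(\partial_{\overline z_j}+z_j).
\]
They are adjoint to each other in $L_2(\CC^2)$, and
$[a_u,a_v^*]=\sum_j\overline u_jv_j$, $[a_u^*,a_v^*]=0$. Write $a_1,a_2$
for the operators corresponding to the standard basis, and let
$N=a_1^*a_1+a_2^*a_2$.

Let $g_\beta$ be the $L_2$ normalization of
$z_1^{\beta_1}z_2^{\beta_2}e^{-|z|^2}$. Every $a_u$ annihilates it. For
any orthonormal basis $u,v$ of $\CC^2$, the functions
\begin{equation}\label{E:Hermite}
(j!\,l!)^{-1/2}(a_u^*)^j(a_v^*)^lg_\beta\qquad(j,l,\beta_1,\beta_2\ge0)
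\end{equation}
form an orthonormal basis of $L_2(\CC^2)$. These are the special Hermite
functions \cite[Chapter 1]{Tha93}. They are eigenfunctions of the
harmonic oscillator $\mathcal H=-\frac14\Delta+|z|^2$, with eigenvalues
$j+l+\beta_1+\beta_2+2$. The norms $\|\mathcal H^kg\|_2$, $k\ge0$, define
the topology of $\Sch(\CC^2)$, and the span of \eqref{E:Hermite} is dense
in this space.

Let $P_u$ be the orthogonal projection onto the closed span of the
functions \eqref{E:Hermite} with $j=0$. It is a contraction for each of
the norms $\|\mathcal H^kg\|_2$, and $a_uP_u=0$.

Fix $\beta$ and $m\ge1$, and consider the span of the functions
\eqref{E:Hermite} with $j+l=m$. This space does not depend on $u,v$, and
$N=m$ on it. It is a copy of the $m$-th symmetric power of $\CC^2$, so it
has dimension $m+1$, and $U(2)$ acts on it unitarily and irreducibly by
acting on the subscripts of the operators $a^*$. On this space,
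$a_u^*P_ua_u$ is the orthogonal projection onto the line spanned by
$a_u^*(a_v^*)^{m-1}g_\beta$. The average of these projections over
$u\in S^3$ commutes with $U(2)$ and has trace $1$. By Schur's lemma, it
is $(m+1)^{-1}$ times the identity.

The range of $a_1^*$ has no component with $m=0$. It follows that
\begin{equation}\label{E:Schur}
a_1^*=\int_{S^3}a_u^*T_u\,du,\qquad a_uT_u=0,\qquad\text{where }\ T_u=P_ua_u(N+1)a_1^*.
\end{equation}
The operators $T_u$ are equicontinuous on $\Sch(\CC^2)$. Both
\eqref{E:Schur} and the continuity of $u\mapsto T_ug$ hold on the span of
\eqref{E:Hermite}, and therefore on all of $\Sch(\CC^2)$.\medskip

{\it Step 3. Return to the group.} Let
$Z_j=\frac12(X_j-iY_j)=\partial_{z_j}+i\overline z_j\partial_t$ and
$Z_u=u_1Z_1+u_2Z_2$. For $\lambda>0$ and $g\in\Sch(\CC^2)$, we have
\begin{align*}
Z_u\bigl(e^{i\lambda t}g(\sqrt\lambda z)\bigr)&=\sqrt{2\lambda}\,e^{i\lambda t}(a_u^*g)(\sqrt\lambda z),\\
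\overline{Z_u}\bigl(e^{i\lambda t}g(\sqrt\lambda z)\bigr)&=-\sqrt{2\lambda}\,e^{i\lambda t}(a_ug)(\sqrt\lambda z).
\end{align*}
Given $\psi\in\mathcal M$, put
$G_\lambda(z)=\widehat\psi(z/\sqrt\lambda,\lambda)$ and
\[
\varphi^u(z,t)=\int_0^\infty e^{i\lambda t}(T_uG_\lambda)(\sqrt\lambda z)\,d\lambda .
\]
The map $\lambda\mapsto G_\lambda\in\Sch(\CC^2)$ is smooth and supported
in $[R^{-3},R^3]$, and each of its derivatives is moderate. The operators
$T_u$ are equicontinuous and depend on neither $\lambda$ nor $R$. Hence
$\varphi^u$ is moderate and continuous in $u$. By \eqref{E:Schur},
\begin{equation}\label{E:Z1}
Z_1\psi=\int_{S^3}Z_u\varphi^u\,du,\qquad\overline{Z_u}\varphi^u=0 .
\end{equation}

The map $\sigma(x_1,y_1,z_2,t)=(2x_1,\frac12y_1,z_2,t)$ is an
automorphism of $\HH$, and composition with it preserves $\mathcal M$.
For a horizontal field $Z$, the formula
$Z^\sigma f=(Z(f\circ\sigma))\circ\sigma^{-1}$ defines another horizontal
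field, and this operation commutes with conjugation. Applying
\eqref{E:Z1} to $\psi\circ\sigma$, we obtain a representation of the same
kind for $Z_1^\sigma\psi$, with the fields $Z_u^\sigma$ in place of
$Z_u$.

The fields $Z_1$ and $Z_1^\sigma=X_1-\frac i4Y_1$ have the same complex
span as $X_1$ and $Y_1$. Since
$\psi=-\frac14(X_1Y_1-Y_1X_1)\partial_t^{-1}\psi$, every
$\psi\in\mathcal M$ equals $Z_1\psi_1+Z_1^\sigma\psi_2$ for some
$\psi_1,\psi_2\in\mathcal M$. Finally, if a pair $(Z,\varphi)$ satisfies
(a), then so does $(\overline Z,\overline\varphi)$.

This gives the required representation of $-\kappa$. The space $\Omega$
consists of four copies of $S^3$, carrying the fields $Z_u$,
$Z_u^\sigma$, $\overline{Z_u}$ and $\overline{Z_u^\sigma}$. Multiplying
the fields, the functions and the measure by absolute constants, we
arrange that $|Z_\omega|\le1$ and that $\Omega$ has measure one.
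\end{proof}

It remains to show that the discs \eqref{E:Disc} are small. We state the
relevant fact for an arbitrary operator, as it will be needed again in
Section \ref{S:Conseq}.

\begin{lemma}\label{L:Small}
Let $X$ be disc dentable, let $(M,\mu)$ be a $\sigma$-finite measure
space, and let $I:L_1(\mu)\to X$ be a bounded operator. For every
$\varepsilon>0$ and every set $E$ of positive measure, there are a subset
$E'\subset E$ of positive measure and $\gamma>0$ such that
$\|I\varphi\|\le\varepsilon\|\varphi\|_1$ whenever
\[
\int\varphi\,d\mu=0,\qquad I\overline\varphi=0,\qquad
\int_{M\setminus E'}|\varphi|\,d\mu\le\gamma\|\varphi\|_1 .
\]
\end{lemma}

\begin{proof}
Let $K$ be the image under $I$ of the set of probability densities
vanishing outside $E$, and let $B_X$ be the closed unit ball of $X$. Some
slice of $K+B_X$ contains no disc of radius $\varepsilon/2$. Let it be
defined by $x^*$ and $\alpha=4\beta$, where we may assume $\beta<1$.

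There is a real $g\in L_\infty(\mu)$ with
$\re x^*(I\eta)=\int g\eta\,d\mu$ for all real $\eta$. The essential
supremum $s$ of $g$ on $E$ equals $\sup_K\re x^*$. Put
$E'=\{q\in E:g(q)>s-\beta\}$. Choose $\gamma\in(0,\frac12)$ with
$4\gamma\|I\|\le\beta$, and choose $b\in X$ with $\|b\|\le1-\beta$ and
$\re x^*(b)>1-2\beta$.

Let $\varphi$ be as in the statement, with $\|\varphi\|_1=1$. For
$|\zeta|\le1$, the function $\eta_\zeta=|\varphi|+\re(\zeta\varphi)$ is a
probability density with mass at most $2\gamma$ outside $E'$. Its
normalized restriction $\eta_\zeta'$ to $E'$ satisfies
$\|\eta_\zeta-\eta'_\zeta\|_1\le4\gamma$, so
$\|I\eta_\zeta-I\eta'_\zeta\|\le\beta$. Therefore
\[
I\eta_\zeta+b\in K+B_X,\qquad\re x^*(I\eta_\zeta+b)>s+1-4\beta .
\]
Thus all points $I\eta_\zeta+b=I|\varphi|+b+\frac\zeta2I\varphi$ lie in
the chosen slice, which forces $\|I\varphi\|\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
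Let $Z$ and $\varphi\ne0$ be as in Lemma \ref{L:Disc}. We claim that
\begin{equation}\label{E:ae}
\lim_{r\downarrow0}\|I_Z\varphi_{p,r}\|=0\qquad\text{for almost every }p.
\end{equation}
Otherwise, for some $\varepsilon>0$, the upper limit exceeds
$\varepsilon\|\varphi\|_1$ on a Borel set $E$ of positive measure. Apply
Lemma \ref{L:Small} to $I_Z$. Lebesgue measure on $(\HH,d)$ is doubling,
so $E'$ contains a density point $p$ of itself. As $\varphi$ is bounded
and integrable, $\int_{\HH\setminus E'}|\varphi_{p,r}|\to0$ when
$r\downarrow0$. Lemmas \ref{L:Disc} and \ref{L:Small} give
$\|I_Z\varphi_{p,r}\|\le\varepsilon\|\varphi\|_1$ for all small $r$,
contrary to $p\in E$.

Now fix an integer $R\ge2$. The quantity
$\|I_{Z_\omega}\varphi^\omega_{p,r}\|$ is bounded and continuous in
$(\omega,p,r)$. By \eqref{E:ae}, Fubini's theorem and dominated
convergence, its integral over $\Omega$ tends to zero with $r$ for almost
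every $p$. For such $p$, Lemma \ref{L:Span}(c) yields
\[
\limsup_{r\downarrow0}\frac{\|F(p\,(0,r^2))-F(p)\|}r\le\frac CR .
\]
Let $R\to\infty$. The last assertion of the theorem follows from
$d(p,p\,(0,r^2))=r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Quant}]
We may assume that $n\ge8$. A Lipschitz map from a subset of a doubling
space into a Banach space extends to the whole space, and its Lipschitz
constant grows by a factor depending only on the doubling constant
\cite{LN05}. Thus there are a $1$-Lipschitz map $F:\HH\to X$ and a number
$D_1\in[2,CD]$ with $\|F(p)-F(q)\|\ge2d(p,q)/D_1$ on $B_n$.

Call a pair $(p,r)$ {\it good} if $|p|\le n/2$ and $8D_1\le r\le n/4$.
Every point of $\HH$ is within distance $2$ of $\HH_\ZZ$. So, for a good
pair,
\begin{equation}\label{E:Lower}
\|F(p\,(0,r^2))-F(p)\|\ge\frac{2(r-4)}{D_1}-4\ge\frac r{D_1}.
\end{equation}

Let $w$ be the probability density proportional to $(1+|z|^2+t^2)^{-4}$.
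The functions $|q|w(q)$, $X_jw$ and $Y_jw$ are integrable. Apply Lemma
\ref{L:Span} with $R=CD_1$, so that the error in (c) is at most
$1/(2D_1)$. By (b), dividing the functions $\varphi^\omega$ by a fixed
power of $D$ produces functions $\phi^\omega$ such that
$|\phi^\omega|\le w$ and
$\|X_j\phi^\omega\|_1,\|Y_j\phi^\omega\|_1\le1$. By (c) and
\eqref{E:Lower}, there is an absolute constant $a_0\ge1$ such that, for
$\varepsilon=D^{-a_0}$ and every good pair,
\[
\int_\Omega\|I_{Z_\omega}\phi^\omega_{p,r}\|\,d\omega\ge4\varepsilon .
\]
The integrand is at most $1$, so it is at least $2\varepsilon$ on a set
of measure at least $2\varepsilon$.

Put $\gamma=\varepsilon H_X(\varepsilon)$; we may assume that $\gamma>0$.
Define
\[
\Phi(p,r)=\int_\Omega\|I_{Z_\omega}w_{p,r}\|\,d\omega\in[0,1],\qquad
\eta^{\omega,\theta}=w+\re(e^{i\theta}\phi^\omega).
\]
By \eqref{E:Disc}, \eqref{E:PL} and the convexity of the norm, for all
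$(p,r)$ we have
\begin{equation}\label{E:Gain}
\frac1{2\pi}\int_\Omega\int_0^{2\pi}\|I_{Z_\omega}\eta^{\omega,\theta}_{p,r}\|\,d\theta\,d\omega
\ge\Phi(p,r)+2\gamma\,\mathbf 1_{\{(p,r)\text{ is good}\}}.
\end{equation}

We now bound the left-hand side by values of $\Phi$ at a smaller scale.
Let $\eta=\eta^{\omega,\theta}$ and $L\ge2$. Every $g\in\HH$ is a product
of elements of the form $(z,0)$ whose norms sum to at most $C|g|$,
because central elements are commutators. Since the $L_1$ norms of
$X_j\eta$ and $Y_j\eta$ are at most $C$, this gives
$\|\eta(\,\cdot\,g)-\eta\|_1\le C|g|$. Consequently, the function
\[
\int_\HH\eta(q)\,w_{q,1/L}\,dq=\int_\HH\eta\bigl(\,\cdot\,(\delta_{1/L}q)^{-1}\bigr)\,w(q)\,dq
\]
is within $C_1/L$ of $\eta$ in $L_1$, where $C_1\ge1$ is absolute. As
$(w_{q,1/L})_{p,r}=w_{p\delta_rq,\,r/L}$, we get
\[
\|I_{Z_\omega}\eta_{p,r}\|\le\int_\HH\|I_{Z_\omega}w_{p\delta_rq,\,r/L}\|\,\eta(q)\,dq+\frac{C_1}L .
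\]
The mean of $\eta^{\omega,\theta}$ over $\theta$ is $w$. Taking
$L=2C_1/\gamma$ and using \eqref{E:Gain}, we arrive at
\begin{equation}\label{E:Step}
\int_\HH\Phi(p\,\delta_rq,r/L)\,w(q)\,dq\ge\Phi(p,r)+2\gamma\,\mathbf 1_{\{(p,r)\text{ is good}\}}-\frac\gamma2 .
\end{equation}

Let $q_0,q_1,\dots$ be independent random points with density $w$. Put
$r_k=cnL^{-k}$, $p_0=(0,0)$ and $p_{k+1}=p_k\,\delta_{r_k}q_k$. If the
absolute constant $c\le\frac14$ is small enough, then
$\mathbb E|p_k|\le n/4$ for all $k$. So, as long as $r_k\ge8D_1$, the
pair $(p_k,r_k)$ is good with probability at least $\frac12$, and
\eqref{E:Step} gives
\[
\mathbb E\,\Phi(p_{k+1},r_{k+1})\ge\mathbb E\,\Phi(p_k,r_k)+\frac\gamma2 .
\]
Since $0\le\Phi\le1$, there are at most $2/\gamma$ such values of $k$.
Hence $cn\le8D_1L^{2/\gamma}$. Using $D\le1/\gamma$ and
$H_X(\varepsilon)\le\varepsilon$, we conclude that
\[
\log n\le C\gamma^{-2}\le C\,H_X(D^{-a_0})^{-4}.
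\]
As $H_X$ is nondecreasing, any sufficiently large $a\ge a_0$ has the
required property.
\end{proof}

\section{Consequences and discussion}\label{S:Conseq}

To apply Theorem \ref{T:Quant}, we recall four facts. The first three are
in \cite{DGT84}, and the last is in \cite{Tom84}.
\begin{itemize}
\item If $X$ is complex uniformly convex, then so is $L_p(X)$ for
$1\le p<\infty$.
\item Duals of $C^*$-algebras, and hence preduals of von Neumann
algebras, have modulus of power type $2$ (Haagerup).
\item A complex Banach lattice which is $q$-concave with constant $1$,
where $2\le q<\infty$, has modulus of power type $q$.
\item If a symmetric sequence space $E$ is $q$-concave with constant $1$,
where $2\le q<\infty$, then the unitary ideal $S_E$ has modulus of power
type $q$.
\end{itemize}

By the first fact, $\HH_\ZZ$ does not embed into $L_1(X)$ for any
superreflexive $X$. By the second, it does not embed into the trace
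class. In dimension five this answers the question recalled in
\cite{NPS20}. The last two facts give a metric characterization.

\begin{corollary}\label{C:Test}
Let $X$ be a Banach lattice or a unitary ideal $S_E$. The following are
equivalent:
\begin{itemize}
\item[{\rm(i)}] $X$ does not have finite cotype;
\item[{\rm(ii)}] every locally finite metric space admits a bilipschitz
embedding into $X$;
\item[{\rm(iii)}] $\HH_\ZZ$ admits a bilipschitz embedding into $X$.
\end{itemize}
If these conditions fail, then for some $c>0$ every embedding of $B_n$
into $X$ has distortion at least $c(\log n)^c$.
\end{corollary}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is the theorem of Baudier and
Lancien \cite{BL08}, and (ii)$\Rightarrow$(iii) is trivial. A lattice of
finite cotype is $q$-concave for some $q\in[2,\infty)$ and can be
renormed so that the constant is $1$ \cite[Sections 1.d and 1.f]{LT79}.
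This renorming preserves symmetry. If $S_E$ has finite cotype, then so
does its diagonal $E$. In both cases Theorem \ref{T:Quant} applies after
renorming and, if necessary, complexification.
\end{proof}

Laakso graphs cannot play the role of $\HH_\ZZ$ here, since they embed
into $L_1$. The situation changes when squares are doubled in place of
edges. Spaces of this kind were introduced by Lee and Sidiropoulos
\cite{LS11}, who proved that they do not embed into $L_1$.

\begin{definition}\label{D:Laakso2}
Let $\Lambda_0=[0,1]^2$. To obtain $\Lambda_n$, cut each square of
$\Lambda_{n-1}$ into nine squares of side $3^{-n}$ and attach a second
copy of the middle one along its boundary. We give $\Lambda_n$ its length
metric, so that the inclusions $\Lambda_{n-1}\subset\Lambda_n$ are
isometric. The {\it two-dimensional Laakso space} $\Lambda$ is the
completion of $\bigcup_n\Lambda_n$.
\end{definition}

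\begin{proposition}\label{P:Laakso}
The space $\Lambda$ admits no bilipschitz embedding into a disc dentable
Banach space.
\end{proposition}

\begin{proof}
Suppose that $X$ is disc dentable and that $F:\Lambda\to X$ satisfies
$d(p,q)/D\le\|F(p)-F(q)\|\le d(p,q)$. A sequence
$s\in\{0,1\}^{\mathbb N}$ determines a $1$-Lipschitz map
$j_s:[0,1]^2\to\Lambda$. At step $n$, it uses the original middle squares
if $s_n=0$ and their second copies if $s_n=1$.

Let $\mu$ be the product probability measure on
$M=[0,1]^2\times\{0,1\}^{\mathbb N}$. For a constant complex vector field
$Z$ in the plane, there is a bounded operator $I_Z:L_1(\mu)\to X$ with
\[
x^*(I_Z\eta)=\int_M\eta(x,s)\,Z(x^*Fj_s)(x)\,d\mu\qquad(x^*\in X^*).
\]
Indeed, on the span of products of functions in $C_c^\infty((0,1)^2)$
with continuous functions of $s$, it is given by
$-\int F(j_sx)\,Z\eta\,d\mu$.

For nonreal $\tau$, let $Z=\partial_2-\overline\tau\partial_1$ and
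$P=(x_1+\tau x_2)^{k+1}$. Then $\overline ZP=0$, and $ZP$ is a nonzero
multiple of $(x_1+\tau x_2)^k$. These powers span all polynomials, which
are dense in $L_1([0,1]^2)$. We use them to approximate a probability
density concentrated near $x_0=(\frac13,\frac13)$. This gives fields
$Z^1,\dots,Z^m$ and nonzero polynomials $P_1,\dots,P_m$ such that
$\overline{Z^i}P_i=0$ and
\begin{equation}\label{E:Poly}
\left\|g(x_0)-\sum_{i=1}^m\int_{[0,1]^2}g\,Z^iP_i\right\|\le\frac1{3D}
\end{equation}
for every $2$-Lipschitz $g:[0,1]^2\to X$ vanishing on the boundary.

Let $A\subset M$ be the product of a triadic square of side $3^{1-n}$ and
a cylinder $S$ prescribing $s_1,\dots,s_{n-1}$. Let $\vartheta$ be the
homothety of $[0,1]^2$, with ratio $3^{-n}$, onto the middle ninth of
that square. For $b\in\{0,1\}$, let $g_b(x)$ be the mean of
$F(j_s\vartheta x)$ over those $s\in S$ with $s_n=b$. The map
$g=3^n(g_0-g_1)$ is $2$-Lipschitz and vanishes on the boundary. The point
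$j_s\vartheta x_0$ does not depend on $s_{n+1},s_{n+2},\dots$, and its
two positions are $2\cdot3^{-n-1}$ apart. Hence $\|g(x_0)\|\ge2/(3D)$.

Put $\varphi_i(\vartheta x,s)=9(-1)^{s_n}P_i(x)/\mu(A)$ for
$x\in[0,1]^2$ and $s\in S$, and let $\varphi_i=0$ elsewhere. Then
$\int\varphi_i\,d\mu=0$ and $\|\varphi_i\|_1=\|P_i\|_1$. Integration by
parts gives
\[
I_{Z^i}\varphi_i=-\frac12\int g\,Z^iP_i,\qquad
I_{Z^i}\overline{\varphi_i}=-\frac12\int g\,Z^i\overline{P_i}=0 .
\]
By \eqref{E:Poly}, $\sum_i\|I_{Z^i}\varphi_i\|\ge1/(6D)$ for every $A$.

Now choose $\varepsilon>0$ with $\varepsilon\sum_i\|P_i\|_1<1/(6D)$.
Applying Lemma \ref{L:Small} to $I_{Z^1},\dots,I_{Z^m}$ in turn, we
obtain sets $E_1\supset\dots\supset E_m$ of positive measure. By the
martingale convergence theorem, $\mu(A\setminus E_m)/\mu(A)$ is
arbitrarily small for suitable $A$. For such $A$, the lemma gives
$\|I_{Z^i}\varphi_i\|\le\varepsilon\|P_i\|_1$ for all $i$, a
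contradiction.
\end{proof}

The best known complex analogue of the RNP is the {\it analytic RNP},
which requires bounded $X$-valued analytic functions on the unit disc to
have radial limits almost everywhere. It holds in $L_1$ and in all spaces
with the RNP, so one might expect it to suffice in Theorem \ref{T:Main}.
A complex Banach lattice has it if and only if it does not contain $c_0$
\cite{BD82}. The next result therefore shows that it does not suffice.
The construction uses the interpolation method of \cite{DFJP74} and is
akin to Talagrand's example \cite{Tal84}.

\begin{proposition}\label{P:KB}
The group $\HH$ admits a bilipschitz embedding into a Banach lattice
which does not contain $c_0$.
\end{proposition}

\begin{proof}
For $k\in\ZZ$, let $N_k$ be a maximal $2^k$-separated subset of $\HH$.
Let $J$ be the set of pairs $j=(k,v)$ with $v\in N_k$ and
$|v|\ge2^{k+2}$. Put $\psi_j(p)=\max\{0,2^{k+1}-d(p,v)\}$, and let $U_j$
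be the support of $\psi_j$. Note that $|p|\ge2^{k+1}$ on $U_j$.

Let $Y$ be the $c_0$-sum over $J$ of copies of the real space
$L_1(0,\infty)$. Define $F(p)=(\mathbf 1_{(0,\psi_j(p))})_{j\in J}\in Y$.
Given distinct $p,q$ with $|p|\ge|q|$, choose $k$ with
$2^{k+4}\le d(p,q)<2^{k+5}$ and $v\in N_k$ with $d(p,v)\le2^k$. Then
$j=(k,v)\in J$, $\psi_j(p)\ge2^k$ and $\psi_j(q)=0$. Hence
\begin{equation}\label{E:Y}
\|F(p)-F(q)\|_Y\ge d(p,q)/32 .
\end{equation}

Let $W$ consist of those $y\in Y$ for which there is a positive Borel
measure $\mu$ on $\HH$, of mass at most $1$, such that
$|y_j(s)|\,ds\le(\psi_j)_*\mu$ on $(0,\infty)$ for all $j$. This is a
solid convex subset of $B_Y$. Any distinct $p,q$ are joined by a curve of
length $\ell\le Cd(p,q)$. Since each $\psi_j$ is $1$-Lipschitz, the
normalized length measure of this curve shows that
$(F(p)-F(q))/\ell\in W$.

Let $\|\cdot\|_{(m)}$ be the gauge of $2^mW+2^{-m}B_Y$, which is an
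equivalent lattice norm on $Y$. Let $X$ be the Banach lattice of all
$x\in Y$ with $\|x\|_X=\sum_{m\ge1}\|x\|_{(m)}<\infty$. Then
$W\subset B_X\subset3B_Y$. Since $F$ vanishes at the identity, this and
\eqref{E:Y} show that $F$ is a bilipschitz embedding into $X$.

By \cite[Theorem 1.c.4]{LT79}, it remains to show that every increasing
sequence $x^n\ge0$ with $\|x^n\|_X<1$ converges in $X$. Let $x$ be its
coordinatewise limit, and fix $m$. We have
\[
x^n_j(s)\,ds\le2^m(\psi_j)_*\mu_n+\nu_{n,j},
\]
where $\mu_n$ has mass at most $1$ and $\nu_{n,j}$ has mass at most
$2^{-m}$. Passing to vague limits along a subsequence, we obtain
$x_j(s)\,ds\le2^m(\psi_j)_*\mu+\nu_j$ on $(0,\infty)$, with the same
bounds on the masses. The atoms of $\mu$ contribute a measure carried by
a countable set. So, if $\mu'$ is the nonatomic part of $\mu$, then
\[
\|x_j\|_{L_1}\le2^m\mu'(U_j)+2^{-m}.
\]

We claim that $\mu'(U_j)\to0$ as $j$ leaves finite subsets of $J$.
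Otherwise, infinitely many $U_j$ would have measure bounded from below,
and they would all meet a fixed ball. Their indices $k$ would then be
bounded from above, with each value occurring finitely often. Thus their
diameters would tend to zero, and $\mu'$ would have an atom.

As $m$ is arbitrary, $x\in Y$. Since $0\le x-x^n\le x$, it follows that
$x^n\to x$ in $Y$, and hence in each norm $\|\cdot\|_{(m)}$. Therefore
$\|x\|_X\le1$, and dominated convergence in the sum over $m$ gives
$x^n\to x$ in $X$.
\end{proof}

Two questions are left open. First, our argument does not reach the
three-dimensional Heisenberg group. In one complex variable,
$a_u^*P_ua_u$ vanishes on all levels $m\ge2$, and \eqref{E:Schur} fails.
We do not know whether that group embeds into some complex uniformly
convex space. Second, the exponent in Theorem \ref{T:Quant} is not sharp
for particular spaces. The distortion of $B_n$ in $L_1$ is of order
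$\sqrt{\log n}$ \cite{NY18}, and we do not know whether the same holds in
every space whose modulus has power type $2$.

\end{document}
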